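\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}
\newcommand{\E}{\mathbf{E}}

\title{\textbf{$(\Delta+2)$-Edge Coloring in Polylogarithmic Parallel Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the parallel complexity of edge coloring near Vizing's bound. Every simple graph of maximum degree $\Delta$ has a $(\Delta+1)$-edge coloring. However, published PRAM algorithms that use $\Delta+O(1)$ colors take time polynomial in $\Delta$, and those that run in polylogarithmic time need about $\sqrt{\Delta}$ extra colors.

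We show that a $(\Delta+2)$-edge coloring can be found in polylogarithmic time by a randomized PRAM algorithm with a linear number of processors. The algorithm also runs in polylogarithmically many rounds of low-space MPC and of the Congested Clique.
\end{abstract}

\section{Introduction}

Parallel and distributed coloring is well understood at the \emph{greedy threshold}, where there are enough colors to extend every partial solution. Coy, Czumaj, Davies and Mishra~\cite{CCDM} showed that (degree+1)-list coloring, a very general problem of this kind, takes a constant number of rounds in the Congested Clique. Polylogarithmic-time PRAM algorithms for greedy colorings go back to Luby~\cite{Luby}. Much less is known below the threshold, where a partial solution may have to be changed before it can be extended.

Edge coloring is the standard example. Here the task is to color the edges of a simple graph, with $n$ vertices, $m$ edges and maximum degree $\Delta$, so that edges with a common endpoint get different colors. The greedy threshold is $2\Delta-1$. Vizing~\cite{Vizing} proved that $\Delta+1$ colors suffice, and it is NP-complete to decide whether $\Delta$ colors do~\cite{Holyer}. Vizing's proof adds one edge at a time and recolors a long path for each. In 1987, Karloff and Shmoys~\cite{KS} parallelized it for graphs of polylogarithmic degree. For general graphs the following question remained.

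\begin{quote}
\emph{How close to Vizing's bound can we get in polylogarithmic parallel time?}
\end{quote}

We show that one more color is enough.

\begin{theorem}\label{thm:main}
There is a randomized PRAM algorithm with $O(m+n)$ processors that, with high probability, finds a $(\Delta+2)$-edge coloring of any simple graph in $O(\log^8\Delta\cdot\log^3 n)$ time. It can be run in the same number of rounds in low-space MPC with $O(m+n)$ global space, and in the Congested Clique.
\end{theorem}

The same method reaches Vizing's bound itself when the vertices of maximum degree are locally rare, however large $\Delta$ is.

\begin{theorem}\label{thm:exact}
If every vertex has at most $h$ neighbors of degree $\Delta$, then a $(\Delta+1)$-edge coloring can be found with high probability in $O((h+\log\Delta)^5\log^3\Delta\cdot\log^3 n)$ time, in the same models.
\end{theorem}

We do not obtain $\Delta+1$ colors in polylogarithmic time on all graphs, and our analysis relies on randomness in an essential way. Both points remain open. We have not tried to optimize the exponents.

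\subsection{Background and Related Works}

Bipartite graphs can be edge colored optimally in NC~\cite{LPV}. For general graphs, Karloff and Shmoys~\cite{KS} gave a $(\Delta+1)$-edge coloring algorithm with running time $\mathrm{poly}(\Delta,\log n)$. Later improvements remain polynomial in $\Delta$; see~\cite{EK} and the references there. Karloff and Shmoys also gave a randomized polylogarithmic-time algorithm with $\Delta+O(\Delta^{1/2+\varepsilon})$ colors, for any fixed $\varepsilon>0$. It was derandomized by Berger and Rompel~\cite{BR} and by Motwani, Naor and Naor~\cite{MNN}. We are not aware of a published polylogarithmic-time PRAM algorithm with $\Delta+O(1)$ colors.

\paragraph{Distributed and massively parallel algorithms.}
In the LOCAL model, Chang et al.~\cite{CHLPU} reach $\Delta+\widetilde O(\sqrt\Delta)$ colors in polylogarithmic time. In $\mathrm{poly}(\Delta,\log n)$ rounds, Su and Vu~\cite{SV} reach $\Delta+2$ colors and Bernshteyn~\cite{Bernshteyn} reaches $\Delta+1$. For recent work in CONGEST and on bipartite graphs, see~\cite{BMV,BNN,BBN}. In MPC with linear local space, Behnezhad et al.~\cite{BDHKS} use $\Delta+\widetilde O(\Delta^{3/4})$ colors and a constant number of rounds.

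\paragraph{Sequential algorithms.}
Our techniques are closest to those of fast sequential algorithms. Assadi et al.~\cite{ABBCSZ1} compute a $(\Delta+1)$-edge coloring in near-linear time. They swap two-colored paths so that many uncolored edges can be handled with the same two colors, and their later \emph{type sparsification}~\cite{ABBCSZ2} does this gradually. We take the idea of aligning types from these papers. Our forks are a variant of Vizing's fans and of the u-fans of Gabow et al.~\cite{GNKLT}. Inserting vertices rather than edges is the approach of Ehrenfeucht, Faber and Kierstead~\cite{EFK}. Swapping all two-colored components at random is the basic move of the Wang--Swendsen--Koteck\'y dynamics~\cite{WSK}. The new ingredient is the coupling of two such processes in Section~\ref{sec:align}.

\subsection{Technical Overview}

Vizing's proof colors one more edge using a structure that we call a \emph{fork}. A fork has a center $u$ that misses a color $\alpha$, and two neighbors $x,y$ of $u$ that miss a color $\beta$. By local recoloring at $u$, an uncolored edge can be moved to either $ux$ or $uy$. The $(\alpha,\beta)$-path that starts at $u$ ends at no more than one of $x$ and $y$. After swapping it, we can color the edge to the other one.

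With $\Delta+2$ colors, every vertex misses at least two. The search for a fork then branches at every step, and finds one with only $O(\log\Delta)$ edges. This is our only use of the extra color.

Call $(\alpha,\beta)$ the \emph{type} of the fork. Forks can be used simultaneously if their types form a matching on the colors. A matching may cover only about a $1/\Delta$ fraction of the forks, and this is the main source of the factor $\mathrm{poly}(\Delta)$ in earlier work. We would like to change the types first.

A natural plan is to send each missing color down a binary tree of color buckets, one level at a time, much as nodes descend the bucket tree in~\cite{CCDM}. The difficulty is that moving a missing color means swapping a path, and this also moves a missing color at the far end. That color may belong to another fork. If a constant fraction of the forks is lost at each of $\log\Delta$ levels, the total loss is again polynomial in $\Delta$. One could try to serve only a sparse random subset of the forks. But after the first level the coloring depends on that subset, and nothing prevents later paths from joining its members to each other.

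Our solution is to \emph{hide} the subset. We put the colors $\alpha$ and $\beta$ in two disjoint palettes. In each palette we swap every two-colored component according to a fair coin. The subset is used only to decide which coins of the first palette are tied to which coins of the second. Each palette, viewed on its own, then evolves independently of the subset. Every collision takes place inside a single palette, so collisions stay as rare as they are at the first level. Meanwhile the ties steer $\alpha$ and $\beta$ to corresponding leaves of the two trees.

\section{Preliminaries}

We use the CREW PRAM. In low-space MPC, each machine stores and communicates $n^{\delta}$ words per round, for a fixed $\delta>0$. In the Congested Clique, each pair of the $n$ nodes exchanges $O(\log n)$ bits per round. ``With high probability'' means with probability at least $1-n^{-c}$ for an arbitrary fixed $c$.

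\subsection{Notation}

We assume $\Delta\ge2$. Logarithms are to base two. The number of colors is $k=\Delta+2$, except in the proof of Theorem~\ref{thm:exact}, and $L=\lceil\log k\rceil$.

All colorings $\varphi$ are proper partial edge colorings. A color $c$ is \emph{missing} at $v$ if no edge at $v$ has color $c$. In that case the pair $(v,c)$ is a \emph{slot}.

We use the following selection rule twice.

\begin{fact}\label{fact:select}
Suppose that each of a set of objects conflicts with fewer than $D$ others. Order the objects at random, and keep those that precede all objects they conflict with. The kept objects have no conflicts, and each object is kept with probability at least $1/D$.
\end{fact}

\subsection{Two-Colored Components}

For colors $c\ne c'$, a \emph{$(c,c')$-component} is a connected component of the spanning subgraph formed by the edges of these two colors. It is a single vertex, a path, or a cycle. It \emph{contains} the slots of color $c$ or $c'$ at its vertices.

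\emph{Swapping} a component exchanges $c$ and $c'$ on its edges. A slot $(v,c)$ in the component \emph{moves} to $(v,c')$, and vice versa. The following facts are immediate, and hold in multigraphs as well.

\begin{fact}\label{fact:kempe}
Each $(c,c')$-component contains at most two slots. Given pairwise disjoint pairs of colors, any set of their components can be swapped simultaneously. The result is a proper coloring with the same uncolored edges, in which distinct slots have moved to distinct slots.
\end{fact}

\subsection{Routes, Finishers and Forks}

\begin{definition}
A \textbf{route} at a vertex $u$ is a sequence $v_0,\dots,v_j$ of distinct neighbors of $u$, with $j\ge0$, such that $uv_0$ is uncolored and, for $1\le a\le j$, the edge $uv_a$ has a color that is missing at $v_{a-1}$.

The \emph{end} of the route is $v_j$, and its \emph{colors} are $\varphi(uv_1),\dots,\varphi(uv_j)$. Its \emph{resources} are the edges $uv_0,\dots,uv_j$ and the slots $(v_{a-1},\varphi(uv_a))$. \emph{Rotating} the route gives $uv_{a-1}$ the old color of $uv_a$ for $1\le a\le j$, and leaves $uv_j$ uncolored.
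\end{definition}

\begin{definition}
A \textbf{finisher} with center $u$ is a route at $u$ with end $x$, together with two slots $(u,c)$ and $(x,c)$. \emph{Applying} it means rotating the route and coloring $ux$ with $c$.

A \textbf{raw fork} with center $u$ consists of two routes at $u$ with distinct ends $x,y$, together with three slots $(u,\alpha)$, $(x,\beta)$ and $(y,\beta)$. The two routes may overlap. We call $(u,\alpha)$ the \emph{center slot} and $(\alpha,\beta)$ the \emph{type}. A raw fork is a \textbf{fork} if $\alpha\ne\beta$ and $\beta$ is not a color of either route.
\end{definition}

Note that $\alpha$ is never a route color, since it is missing at $u$. The resources of a finisher or raw fork are those of its routes, together with its named slots. A family is \emph{disjoint} if no two of its members share a resource.

\begin{lemma}\label{lem:disjoint}
Take a disjoint family of finishers and raw forks. Simultaneously, apply any of the finishers, and rotate a prefix of one route in any of the raw forks. Then:
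\begin{enumerate}
\item the coloring remains proper, and each applied finisher reduces the number of uncolored edges by one;
\item no member changes an edge or uses up a slot of another member;
\item if a rotation in a raw fork with center $u$ uncolors an edge $uw$ of color $c$, then $(w,c)$ is a slot afterwards.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a member gives color $c$ to an edge at a vertex $w$. There are two possibilities. Either $(w,c)$ was a slot, and the member owns it. Or $w$ is the member's center, and the member owns the old $c$-edge at $w$ and takes the color away from it. In both cases no other member can place $c$ at $w$, and no old $c$-edge remains there. This gives the first two statements.

In the third statement, $(w,c)$ was not a slot, and the old $c$-edge at $w$ belongs to a member whose center is $u\ne w$. So no member places $c$ at $w$.
\end{proof}

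\section{The Edge Coloring Algorithm}

We insert the vertices in $O(\log\Delta)$ random batches. This ensures that few centers compete for the same slot.

Let $r=\lceil\log\Delta\rceil$. Every vertex independently draws a \emph{rank} in $\{0,\dots,r\}$, with $\Pr[\text{rank}\ge i]=2^{-i}$. Let $C_i$ be the set of vertices of rank $i$, and let $G_i$ be the subgraph induced by the vertices of rank at most $i$. Let $n_i(w)$ be the number of neighbors of $w$ in $C_i$, and let $n_{>i}(w)$ be the number of its neighbors of rank greater than $i$.

\begin{lemma}\label{lem:ranks}
For some $\Lambda=O(\log n)$, with high probability, all $w$ and $i$ satisfy
\[
n_i(w)\le\Lambda\bigl(1+\lfloor n_{>i}(w)/2\rfloor\bigr).
\]
\end{lemma}

\begin{proof}
Let $\Lambda\ge6$ be a sufficiently large multiple of $\log n$. For $i=r$, the variable $n_r(w)$ is binomial with mean at most one, so a Chernoff bound gives $n_r(w)\le\Lambda$ with high probability.

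For $i<r$, condition on $N=n_i(w)+n_{>i}(w)$. If $N\le\Lambda$ there is nothing to prove. Otherwise $n_{>i}(w)$ is binomial with parameters $N$ and $1/2$, so it is at least $N/4$ with high probability. Then $n_i(w)\le3n_{>i}(w)\le6(1+\lfloor n_{>i}(w)/2\rfloor)$. A union bound completes the proof.
\end{proof}

From now on we assume that the conclusion of Lemma~\ref{lem:ranks} holds.

\begin{algo}[\textsc{EdgeColor}]\label{alg:main}
Draw the ranks. For $i=0,\dots,r$, run \emph{stage} $i$, which repeats the following steps $\Theta(L^6\log^2n)$ times on $G_i$.
\begin{enumerate}
\item Run \textsc{FindForks} to obtain a disjoint family of finishers and forks. Apply the finishers.
\item Run \textsc{Align} on the forks.
\item Run \textsc{Activate} on the forks returned by \textsc{Align}.
\end{enumerate}
\end{algo}

All centers used in stage $i$ belong to $C_i$. Suppose that $G_{i-1}$ is fully colored when the stage begins. Then every uncolored edge of $G_i$ has an endpoint in $C_i$. This remains true throughout the stage, because swaps do not move uncolored edges and rotations keep them at their centers.

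Put $\ell=4L$, and let $\lambda$ be the current number of uncolored edges of $G_i$. We prove the following three properties.
\begin{enumerate}
\item \textsc{FindForks} returns $\Omega(\lambda/(\ell^2\log n))$ finishers and forks in expectation, each with at most $\ell$ route colors (Lemma~\ref{lem:forks}).
\item \textsc{Align} recolors the graph so that, for an expected $\Omega(1/(\ell^2L^2))$ fraction of the forks, the types lie in one matching of colors (Lemma~\ref{lem:align}).
\item \textsc{Activate} colors, in expectation, at least one edge for every two of these forks (Lemma~\ref{lem:activate}).
\end{enumerate}

\section{\textsc{FindForks}}\label{sec:forks}

Throughout this section we work in $G_i$, and every uncolored edge has an endpoint in $C_i$.

\begin{lemma}\label{lem:forks}
\textsc{FindForks} leaves the number $\lambda$ of uncolored edges unchanged. It returns a disjoint family of finishers and forks with centers in $C_i$, each with at most $\ell$ route colors. The expected size of the family is $\Omega(\lambda/(\ell^2\log n))$.
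\end{lemma}

A vertex $w$ has degree at most $\Delta-n_{>i}(w)$ in $G_i$, so it misses at least $2+n_{>i}(w)$ colors. It forms $1+\lfloor n_{>i}(w)/2\rfloor$ disjoint pairs of missing colors, and offers one pair $Q_u(w)$ to each neighbor $u\in C_i$. By Lemma~\ref{lem:ranks}, it can do so while offering each pair to at most $\Lambda$ neighbors.

\subsection{Growing Trees at One Center}\label{sec:trees}

Fix $u\in C_i$ with $t\ge1$ uncolored edges. We grow $t$ vertex-disjoint trees on the neighbors of $u$. Their roots are the other endpoints of the uncolored edges.

An \emph{arc} is a slot $(w,c)$ such that $w$ currently belongs to one of the trees and $c\in Q_u(w)$. The arc is \emph{fresh} if $u$ has an edge of color $c$ and no other arc has color $c$. A fresh arc \emph{leads to} the neighbor $z$ with $\varphi(uz)=c$.

Let $s_0=1$ and $s_{j+1}=\lceil3s_j/2\rceil$. At the start of step $j=0,1,\dots$, every tree that has not stopped has exactly $s_j$ vertices at depth $j$. These form its \emph{frontier}, which carries $2s_j$ arcs. If at least $s_{j+1}$ of these arcs are fresh, the tree selects exactly $s_{j+1}$ of them. For each selected arc $(w,c)$, it adds the vertex that the arc leads to as a child of $w$. Otherwise the tree \emph{stops} in step $j$.

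The trees remain disjoint. Indeed, suppose that a fresh frontier arc $(w,c)$ leads to $z$. Then $z$ is not a root, because $uz$ is colored. If $z$ were already some other vertex of a tree, its parent would carry a second arc of color $c$. Finally, distinct fresh arcs have distinct colors, so they lead to distinct vertices.

By construction, the path from a root to any vertex of its tree is a route at $u$.

\begin{claim}\label{cl:center}
We can select finishers and raw forks with center $u$, of expected number at least $t/(96L)$, with the following properties. Each route has fewer than $2L$ colors. Each edge, and each slot at a neighbor of $u$, is used by at most one of them. Each such slot is an arc. Each slot at $u$ is used by at most two of them.
\end{claim}

\begin{proof}
Since $(3/2)^j\le s_j\le\Delta$ for every step $j$ that takes place, there are at most $2L$ steps. Choose a step $j$ in which at least $t/(2L)$ trees stop, and consider the trees as they were at the start of that step. Each has at most $s_0+\dots+s_j\le3s_j$ vertices, and hence at most $6s_j$ arcs. A tree that stops in this step has at most $s_{j+1}-1<3s_j/2$ fresh frontier arcs. So it has more than $s_j/2$ arcs that are not fresh.

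We define one \emph{candidate} for every arc that is not fresh. If a color has at least two arcs, arrange them cyclically, and let the candidate of each arc consist of that arc and its successor. If a color has exactly one arc and is missing at $u$, the candidate consists of that arc alone. There are at least $ts_j/(4L)$ candidates.

Two candidates conflict if they contain arcs from a common tree. Each arc lies in at most two candidates, and each candidate meets at most two trees. So a candidate conflicts with fewer than $24s_j$ others. Fact~\ref{fact:select} keeps at least $t/(96L)$ candidates in expectation. It never keeps more than $t$.

A kept candidate with a single arc $(x,c)$ gives a finisher, formed by the tree path to $x$ and the slots $(u,c)$ and $(x,c)$. These finishers use distinct colors $c$.

A kept candidate with two arcs $(x,\beta)$ and $(y,\beta)$ has $x\ne y$. Together with the tree paths to $x$ and $y$ and any slot at $u$, it gives a raw fork. Since $u$ misses at least $t$ colors, we can give these raw forks distinct center slots. The remaining properties hold because the kept candidates use disjoint sets of trees.
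\end{proof}

\subsection{Combining the Centers}

\begin{proof}[Proof of Lemma~\ref{lem:forks}]
Apply Claim~\ref{cl:center} at all centers in parallel. Every uncolored edge has an endpoint in $C_i$, so we obtain at least $\lambda/(96L)$ finishers and raw forks in expectation. Each has at most $\ell$ route colors and $O(\ell)$ resources.

An edge is used by at most two of them, one for each endpoint. A slot $(w,c)$ is used by at most $\Lambda$ whose center is a neighbor of $w$, and by at most two whose center is $w$. Each therefore shares a resource with $O(\ell\log n)$ others. Fact~\ref{fact:select} gives a disjoint family of expected size $\Omega(\lambda/(\ell^2\log n))$.

It remains to repair the raw forks that are not forks. If $\alpha=\beta$, we discard one route and obtain a finisher.

Otherwise $\beta$ is a color of one of the routes, say $v_0,\dots,v_j$, with $\varphi(uv_a)=\beta$. We have $a<j$, because the end $v_j$ misses $\beta$. Rotate the prefix $v_0,\dots,v_a$. Now $uv_a$ is uncolored and $v_a$ misses $\beta$. Take the two routes $(v_a)$ and $(v_a,\dots,v_j)$, with the slots $(u,\alpha)$, $(v_a,\beta)$ and $(v_j,\beta)$. This is a fork, since $uv_a$ was the only edge of color $\beta$ at $u$.

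By Lemma~\ref{lem:disjoint}, all these rotations can be made simultaneously. The only new resource of a repaired fork is the slot $(v_a,\beta)$. It was not a slot before, and only the owner of the edge $uv_a$ can have freed it. So the family remains disjoint.
\end{proof}

\section{\textsc{Align} and \textsc{Activate}}\label{sec:align}

This section does not depend on how the forks were found, or on the relation between $k$ and $\Delta$. Whenever components are swapped, the named slots of a fork move as in Fact~\ref{fact:kempe}.

\begin{lemma}\label{lem:align}
Let $\mathcal F$ be a disjoint family of forks, each with at most $\ell$ route colors. \textsc{Align} produces a coloring with the same uncolored edges, distinct colors $a_z,b_z$ indexed by $z\in\{0,1\}^d$ for some $d\le L$, and a disjoint family $\mathcal F'$ of forks in the new coloring, such that:
\begin{enumerate}
\item every fork in $\mathcal F'$ has type $(a_z,b_z)$ for some $z$;
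\item none of the colors $a_z,b_z$ is a route color of a fork in $\mathcal F'$;
\item $\E|\mathcal F'|=\Omega(|\mathcal F|/(\ell^2L^2))$.
\end{enumerate}
\end{lemma}

\subsection{Choosing Two Palettes}

Let $q=2^d$ be the largest power of two that is at most $\max\{1,k/(8\ell)\}$. Then $q/k\ge1/(16\ell)$. Choose $2q$ distinct colors uniformly at random, and name them
\[
A=\{a_z:z\in\{0,1\}^d\},\qquad B=\{b_z:z\in\{0,1\}^d\}.
\]
We call $z$ the \emph{address} of $a_z$ and of $b_z$. A fork of type $(\alpha,\beta)$ is \emph{eligible} if $\alpha\in A$, $\beta\in B$, and none of its route colors lies in $A\cup B$.

\begin{claim}\label{cl:eligible}
Each fork is eligible with probability at least $1/(512\ell^2)$.
\end{claim}

\begin{proof}
The colors $\alpha$ and $\beta$ differ from each other and from all route colors. The probability that $\alpha\in A$ and $\beta\in B$ is at least $(q/k)^2\ge1/(256\ell^2)$. Condition on this event. If $q=1$, the fork is eligible. Otherwise some route color lies in $A\cup B$ with probability at most
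\[
\ell\cdot\frac{2(q-1)}{k-2}\le\frac{k/4}{k-2}\le\frac12.\qedhere
\]
\end{proof}

Fix $A$ and $B$, and discard the forks that are not eligible. We will only swap colors in $A\cup B$, so all routes of the remaining forks stay intact.

\subsection{The Coupled Shuffle}

The two ends of a fork must keep missing the same color. To ensure this, we add for each fork a \emph{virtual edge} $xy$ between its ends, colored $\beta$. The slots of different forks are distinct, so the result is a properly colored multigraph. Whenever the virtual edge is removed, $x$ and $y$ both miss the color it had at that moment.

At \emph{level} $j\in\{1,\dots,d\}$, we pair the colors of $A$ whose addresses differ exactly in bit $j$, and do the same in $B$. The components of these pairs are the \emph{$A$-components} and \emph{$B$-components} of the level. The $B$-components include the virtual edges. A swap at level $j$ changes only bit $j$ of an address.

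Set
\[
\eta=\frac1{8L},\qquad \gamma=\frac1{128L^2}.
\]

\begin{algo}[\textsc{Align}]\label{alg:align}
Choose the palettes and add the virtual edges. Put each eligible fork in the \emph{tracked set} $T$ independently with probability $\gamma$. For $j=1,\dots,d$:
\begin{enumerate}
\item Delete each remaining virtual edge independently with probability $\eta$.
\item Call a fork $f\in T$ \emph{isolated at level $j$} if all of the following hold:
\begin{itemize}
\item its virtual edge is still present;
\item the $B$-component of that edge contains no virtual edge of another fork in $T$;
\item the $A$-component of its center slot contains no center slot of another fork in $T$.
\end{itemize}
\item Swap each $B$-component independently with probability $1/2$.
\item If an $A$-component contains the center slot of an isolated fork, swap it or not so that this slot and the fork's virtual edge have addresses that agree in bit $j$. Swap every other $A$-component independently with probability $1/2$.
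\end{enumerate}
Remove the virtual edges. Return the set $\mathcal F'$ of forks in $T$ that were isolated at every level.
\end{algo}

Step~4 is well defined, because an $A$-component contains the center slot of at most one isolated fork. We keep following the center slot of every eligible fork, even after its virtual edge has been deleted.

Let $X_j$ record, after level $j$, the edges with colors in $A$, their colors, and the center slots of all eligible forks. Let $Y_j$ record the real and virtual edges with colors in $B$, their colors, and the fork to which each virtual edge belongs. The initial states $X_0$ and $Y_0$ are fixed. The next lemma is the key step.

\begin{lemma}\label{lem:hidden}
The sequence $(X_0,\dots,X_d)$ is independent of $T$. The sequence $(Y_0,\dots,Y_d)$ is also independent of $T$.
\end{lemma}

\begin{proof}
The state $Y_j$ is obtained from $Y_{j-1}$ by steps 1 and 3. These use fresh random choices and do not refer to $T$. This proves the second statement.

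For the first, condition on $T$ and on everything that happens before step~3 of level $j$. This determines the $A$-components, the $B$-components and the isolated forks. For a component $K$, let $\xi_K\in\{0,1\}$ indicate whether it is swapped.

Suppose that an $A$-component $K$ contains the center slot of an isolated fork $f$, whose virtual edge lies in the $B$-component $K'$. Then
\[
\xi_K=\xi_{K'}\oplus e_f,
\]
where $e_f$ indicates whether the two addresses of $f$ differed in bit $j$ before this level. The bit $e_f$ is fixed by the conditioning. Distinct isolated forks have distinct components $K'$, and the bits $\xi_{K'}$ are independent and uniform. All other $A$-components use fresh coins. So the bits $\xi_K$, taken over all $A$-components, are independent and uniform.

The $A$-components are determined by $X_{j-1}$. Hence the conditional distribution of $X_j$, given $T$ and $X_0,\dots,X_{j-1}$, depends only on $X_{j-1}$. By induction, the distribution of $(X_0,\dots,X_d)$ is the same for every value of $T$.
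\end{proof}

The two sequences \emph{together} do depend on $T$. This causes no difficulty, since each condition in step~2 concerns only one of them.

\begin{lemma}\label{lem:isolated}
Let $f$ be an eligible fork. Conditioned on $f\in T$, it is isolated at every level with probability at least $1/2$.
\end{lemma}

\begin{proof}
We bound the probability of each of the three ways in which isolation can fail at level $j$. All probabilities are conditioned on $f\in T$.

First, the virtual edge of $f$ is deleted at this level with probability at most $\eta$.

Second, by Fact~\ref{fact:kempe}, the $A$-component of the center slot of $f$ contains the center slot of at most one other fork $g$. Whether $g$ exists, and which fork it is, depends only on $X_{j-1}$. By Lemma~\ref{lem:hidden}, the probability that $g$ exists and is tracked is at most $\gamma$.

Third, suppose that the virtual edge of $f$ survives step~1. Before that step, its $B$-component was a path or a cycle. Walk along it from this edge in either direction. The $p$-th virtual edge that we meet remains connected to the edge of $f$ in this direction only if all $p$ of these edges survive. So the expected number of other virtual edges in the component after step~1 is at most
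\[
2\sum_{p\ge1}(1-\eta)^p\le\frac2\eta.
\]
This set of edges is determined by $Y_{j-1}$ and the deletions, and is therefore independent of $T$. The probability that one of them belongs to a tracked fork is at most $2\gamma/\eta$.

A union bound over the $d\le L$ levels shows that the failure probability is at most
\[
L\left(\eta+\gamma+\frac{2\gamma}{\eta}\right)=\frac18+\frac1{128L}+\frac18<\frac12.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:align}]
By Fact~\ref{fact:kempe}, the coloring stays proper, the uncolored edges do not change, and the center slots stay distinct. Virtual edges at a common vertex have distinct colors, so the slots obtained by removing them are distinct too. Routes are untouched. Thus $\mathcal F'$ is a disjoint family of forks with no route color in $A\cup B$.

For a fork in $\mathcal F'$, the two addresses agree in bit $j$ after level $j$, and later levels do not change that bit. Its final type is therefore $(a_z,b_z)$ for some $z$. By Claim~\ref{cl:eligible} and Lemma~\ref{lem:isolated},
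\[
\E|\mathcal F'|\ge\frac{|\mathcal F|}{512\ell^2}\cdot\frac\gamma2=\Omega\!\left(\frac{|\mathcal F|}{\ell^2L^2}\right).\qedhere
\]
\end{proof}

\subsection{Coloring the Aligned Forks}

\begin{algo}[\textsc{Activate}]
For all $z$ simultaneously, swap each $(a_z,b_z)$-component independently with probability $1/2$. Consider each fork of $\mathcal F'$ whose center slot now has the same color as the slot at one of its ends. Form a finisher from these two slots and the route to that end. Apply all these finishers.
\end{algo}

\begin{lemma}\label{lem:activate}
\textsc{Activate} keeps the coloring proper and reduces the number of uncolored edges by at least $|\mathcal F'|/2$ in expectation.
\end{lemma}

\begin{proof}
The pairs $\{a_z,b_z\}$ are disjoint, so Fact~\ref{fact:kempe} applies. No route is affected.

Consider a fork with slots $(u,a_z)$, $(x,b_z)$ and $(y,b_z)$. A component contains at most two slots, so one of the last two, say $(x,b_z)$, lies in a different component from $(u,a_z)$. With probability $1/2$, exactly one of these two components is swapped. The two slots then have the same color, and the fork gives a finisher.

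Distinct slots move to distinct slots, so the finishers form a disjoint family. Lemma~\ref{lem:disjoint} completes the proof.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider an iteration of stage $i$ that starts with $\lambda$ uncolored edges. By Lemma~\ref{lem:disjoint}, applying the finishers returned by \textsc{FindForks} leaves its forks valid. By Lemmas~\ref{lem:forks}, \ref{lem:align} and~\ref{lem:activate}, the expected number of uncolored edges after the iteration is at most $(1-\rho)\lambda$, where
\[
\rho=\Omega\!\left(\frac1{\ell^4L^2\log n}\right).
\]
After $O(\rho^{-1}\log n)=O(\ell^4L^2\log^2n)$ iterations, this expectation is at most $n^{-c}$ for any desired constant $c$. Since $\ell=4L$, this is the number of iterations in Algorithm~\ref{alg:main}. By Markov's inequality and a union bound over the stages, with high probability each stage $i$ colors all of $G_i$. Finally, $G_r=G$.

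We turn to the implementation. With $O(m+n)$ processors, $O(\log n)$ time suffices for sorting, for prefix sums, and for labeling the components of a union of paths and cycles by pointer jumping~\cite{JaJa}. Each iteration needs $O(\ell)$ such operations on $O(m+n)$ records:
\begin{itemize}
\item A vertex $w$ finds all the missing colors it needs among the first $\deg_G(w)+2$ colors.
\item There are $O(m)$ arcs over all centers. One step of tree growth sorts the arcs and the edges by center and color.
\item Fact~\ref{fact:select} is implemented by giving each object a random $O(\log n)$-bit priority, and taking minima over trees or over resources.
\item Routes are read off by following parent pointers. Their total length is $O(m)$, since the kept candidates at a center use disjoint sets of trees.
\item Each level of \textsc{Align}, and the call to \textsc{Activate}, labels the components of disjoint color pairs once. A component that is a single vertex can be ignored unless it contains a named slot.
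\end{itemize}
An iteration thus takes $O(\ell\log n)$ time. There are $O(L)$ stages, so the total time is
\begin{equation}\label{eq:time}
O(\ell^5L^3\log^3n)=O(\log^8\Delta\cdot\log^3n).
\end{equation}

In low-space MPC with $O(m+n)$ global space, sorting and prefix sums take $O(1)$ rounds~\cite{GSZ}, and so pointer jumping takes $O(\log n)$ rounds. This gives the same bound. Since $m\le n^2$, the machines can be distributed over the nodes of the Congested Clique with $O(n)$ words per node. Lenzen's routing algorithm~\cite{Lenzen} then simulates each round in $O(1)$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $k=\Delta+1$, and call a vertex \emph{tight} if it has degree $\Delta$ in $G$. Only the construction in Section~\ref{sec:trees} needs to change.

A vertex that is not tight offers pairs of missing colors as before. A tight vertex $w$ misses at least $1+n_{>i}(w)$ colors. It offers a single color to each neighbor in $C_i$, and each color to at most $\Lambda$ of them. It therefore carries one arc instead of two. Consider a center $u$ with $t\ge1$ uncolored edges.

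If $t>2h$, we grow the trees as before, except that a tree is retired as soon as its frontier contains a tight vertex. Its arcs still count when freshness is determined. The trees are disjoint, so at most $h$ of them are retired, and at least $t/2$ stop in the ordinary way. The proof of Claim~\ref{cl:center} then goes through with $t/2$ in place of $t$.

If $t\le2h$, we grow a single tree. In each step we add the vertices that all its frontier arcs lead to, until some arc is not fresh. That arc gives one finisher or raw fork, as in Claim~\ref{cl:center}. Until then the frontier never shrinks, and it doubles in every step in which it contains no tight vertex. At most $h$ steps have a tight frontier vertex, so the process ends within $h+L+1$ steps.

In both cases we obtain $\Omega(t/(h+L))$ finishers and raw forks in expectation, each with $O(h+L)$ route colors. Lemma~\ref{lem:forks} therefore holds for a suitable $\ell=O(h+L)$. Section~\ref{sec:align} applies without change. We run $\Theta(\ell^4L^2\log^2n)$ iterations per stage, and the left side of~\eqref{eq:time} gives the stated bound.
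\end{proof}

\end{document}
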